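\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{situation}[equation]{Situation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\GL}{\mathrm{GL}}
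\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\old}{\mathrm{old}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\slp}{sl}

\title{Frobenius slopes in large weight: Gouv\^ea's law for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting distribution of the Newton polygons of the crystalline Galois representations attached to a definite unitary group of any rank, as the weight $\lambda$ tends to infinity in a regular direction. The law is the projection of an explicit convex piece of the Gelfand--Tsetlin polytope, and its density is the asymptotic Littlewood--Richardson coefficient $c^{p\eta}_{\eta,\lambda}$. In rank two it is the law predicted by Gouv\^ea. The proof works for every prime $p$. It uses an overconvergent lift of the Lang map and a $p$-adic estimate for the solutions of Schubert problems.
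\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Background and main result}
Let $p$ be a prime. Guo and Li \cite{GL23} proved that if a prismatic $F$-crystal has Frobenius height in $[a,b]$, then its $i$-th smooth proper pushforward has, modulo $I$-torsion, height in an explicit subinterval of $[a,b+i]$. This is an integral counterpart of Kedlaya's bound on slopes \cite{Ked06}. For a large coefficient, such as a $k$-th symmetric power, the interval has length of order $k$, and one wants to know where in it the slopes lie.

The basic case of this question is the cohomology of a Shimura variety with coefficients in an algebraic representation, which is made of automorphic Galois representations. The answer is already surprising for modular curves. Gouv\^ea \cite{Gou01} found numerically that, in weight $k$ and level prime to $p$, the numbers $v_p(a_p)/k$ become uniformly distributed in $[0,\frac1{p+1}]$. Bergdall and Pollack \cite{BP19} derived this law from their ghost conjecture. Liu, Truong, Xiao and Zhao \cite{LTXZ} proved a version of it for $p\ge 11$ and residual representations that are reducible and very generic at $p$; see also \cite{Wan26}. In higher rank there are the computations of Loeffler \cite{Loe08}, and Ye \cite{Ye20} found the order of growth of the Newton polygon near the boundary of weight space. We have found no limit law in the literature for rank at least $3$, even as a conjecture.

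In this paper we find the law in every rank and prove it. We use the following standard setting.

\begin{situation}\label{situation}
Let $F/F^+$ be a CM extension, unramified at all finite places, with $F^+\neq\Q$. Let $\cG/F^+$ be a unitary group in $n\ge2$ variables, compact at infinity and quasi-split at all finite places. Let $\mathfrak p$ be a place of $F^+$ that splits in $F$ and has $F^+_{\mathfrak p}=\Q_p$, and identify $\cG(F^+_{\mathfrak p})=\GL_n(\Q_p)$. Let $U=\prod U_v$ be a neat level, hyperspecial at the inert places, with $U_{\mathfrak p}=K:=\GL_n(\Z_p)$. At one split place $v_0\nmid p$, let $U_{v_0}$ be maximal and let $\sigma$ be a supercuspidal type for $U_{v_0}$.
\end{situation}

Let $V_\lambda$ be the representation of $\GL_n$ over $\Qpb$ with highest weight $\lambda$. Put
\[
M_\lambda=\{f\colon \cG(F^+)\backslash \cG(\mathbb A^\infty)\to V_\lambda\otimes\sigma^\vee \mid f(gu)=u^{-1}f(g)\text{ for }u\in U\}.
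\]
For $\omega_i=(1^i,0^{n-i})$ we have the commuting semisimple operators
\[
T_if(g)=\sum_{\gamma\in Kp^{-\omega_i}K/K}\gamma f(g\gamma).
\]
If $f$ has eigenvalues $t_i$, let $\slp(f)\in\Q^n$ list, in decreasing order, the valuations of the roots of $\sum_{i=0}^n(-1)^ip^{i(i-1)/2}t_iX^i$, where $t_0=1$. These are the Frobenius slopes at $\mathfrak p$ of the Galois representation of $f$, normalized to have Hodge slopes $\lambda_j+1-j$. Because of the place $v_0$, these representations are among those that Harris and Taylor \cite{HT01} construct from the cohomology with coefficients of unitary Shimura varieties.

For $\xi\in\R^n$ decreasing, let $\GT(\xi)$ be the polytope of real Gelfand--Tsetlin patterns $(g^{(i)}_r)_{1\le r\le i\le n}$ with top row $\xi$. Put $a_{r,i}=g^{(i)}_r-g^{(i-1)}_r$, where $g_i^{(i-1)}=0$, and
\begin{equation}\label{GT functions}
\wt_i=\sum_{r\le i}a_{r,i},\qquad
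\varepsilon_i=\max_{1\le j\le i}\Big(\sum_{r\le j}a_{r,i+1}-\sum_{r<j}a_{r,i}\Big).
\end{equation}
Define the convex polytope
\[
\GT_p(\xi)=\{g\in\GT(\xi)\mid (p-1)\varepsilon_i\le \wt_i-\wt_{i+1}\text{ for }1\le i<n\}.
\]
Let $\mu_\xi$ be the image under $\wt$ of the uniform probability measure on $\GT_p(\xi)$.

\begin{theorem}[Main Theorem]\label{main}
In Situation~\ref{situation}, let $\lambda=\lambda^{(k)}$ be dominant weights with $\lambda/k\to\xi$, where $\xi_1>\dots>\xi_n$. As $f$ runs through an eigenbasis of $M_\lambda$ and $k\to\infty$, the vectors $\slp(f)/k$ become equidistributed with respect to $\mu_\xi$.
\end{theorem}

For $n=2$ and $\xi=(1,0)$, the measure $\mu_\xi$ is uniform on the segment $\{(1-y,y)\mid 0\le y\le\frac1{p+1}\}$. This is Gouv\^ea's law. In general, the integral points of $\GT_p(\lambda)$ of weight $(p-1)\eta$ are counted by
\[
c^{p\eta}_{\eta,\lambda}=\dim\Hom_{\GL_n}(V_{p\eta},V_\eta\otimes V_\lambda).
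\]
So the density of Newton polygons at $(p-1)\eta$ is asymptotically proportional to this coefficient.

We now outline the proof and the contents of the sections. It compares $p$-adic norms on $V_\lambda$ and $M_\lambda$, up to factors $p^{o(k)}$ and outside subspaces of small dimension. Section~\ref{sec norms} sets up this kind of linear algebra, and shows by a rank one estimate why the inequalities defining $\GT_p$ appear.

\subsection*{Constructions}
The iterates of $T_i$ follow straight lines in the Bruhat--Tits building. We must understand how a vector crosses a vertex and how it travels along an edge.

Vertices are treated in Section~\ref{sec Lang}. For $x\in\Q^n$, let $G_x$ be the conjugate of $\GL_n(\overline{\Z}_p)$ by $p^x$, and let $\int$ be the Haar functional on regular functions on $\GL_n$. Lifting the Lang map gives the following inequality.

\begin{theorem}[see Theorem~\ref{Lang}]
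For all small $x$ and all regular functions $\varphi$ of degree $O(k)$ on $\GL_n$, we have $|\int\varphi|\le k^{O(1)}\sup|\varphi|$, the supremum being taken over $(G_x\cap G_{px})\cdot K$.
\end{theorem}

We apply this to vectors in $V_{p\eta}\otimes V_\eta^*$ that lift the graph of Frobenius. The result is a decomposition of almost all of $V_\lambda$ into \emph{slope components} (Proposition~\ref{components}). A vector in the component of slope $\nu$ leaves a vertex at the same rate at which it can enter. The dimensions of the components are distributed according to $\mu_\xi$.

\subsection*{Properties}
Along an edge, one must exclude cancellation in the sum defining $T_i$. Its leading term is a Berezin operator on a space $\Hom(V_\kappa,V_\eta\otimes V_\lambda)$. In Section~\ref{sec Berezin} we use the work of Karp and Purbhoo \cite{KP23} to identify its eigenvalues with Pl\"ucker coordinates of the solutions of a Schubert problem. We then show that few of these coordinates are $p$-adically small, using the determinantal sections of Schofield and Belkale \cite{Bel04}. This leads to the following result.

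\begin{theorem}[see Theorem~\ref{no cancellation}]
On a subspace of $M_\lambda$ of codimension $o(\dim M_\lambda)$, the norm of $T_if$ equals the largest norm of a term of its defining sum, up to a factor $p^{O(k^{9/10})}$.
\end{theorem}

These local results control the singular values of $T_i^m$ for $m$ up to a power of $\log k$. To pass to eigenvalues, we bound the congruences between eigenforms on average, by Rankin--Selberg theory and the product formula (Proposition~\ref{congruences}). Section~\ref{sec distribution} completes the proof.

\subsection*{Byproducts and comments}
\begin{remark}[A volume identity]
The proof shows that
\[
\vol\GT(\xi)=\vol\GT_p(\xi)\cdot\prod_{j=1}^n\frac{p^j-1}{p-1};
\]
see Corollary~\ref{volume}. This is an asymptotic form of the formula of Chastkofsky and Jantzen \cite{Cha81,Jan81} for the multiplicity of the Steinberg module in the restriction of an algebraic representation to the finite group of rational points.
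\end{remark}

\begin{remark}[Scope]
There is no restriction on $p$ or on residual representations. The hypotheses of Situation~\ref{situation} at the places other than $\mathfrak p$, apart from compactness and neatness, enter only in Proposition~\ref{congruences}. We do not treat singular $\xi$, or completions $F^+_{\mathfrak p}\ne\Q_p$. Our argument needs Hecke operators, so it does not answer the opening question for an arbitrary $F$-crystal.
\end{remark}

\subsection*{Notation and conventions}
We work over $\Qpb$, with ring of integers $\cO$ and $|p|=p^{-1}$, and we fix compatible rational powers of $p$. Put $G=\GL_n$ and $d=n(n-1)/2$. Weights and coweights are identified with vectors in $\Q^n$, with the standard pairing. The simple roots are $\alpha_j$, with root vectors $e_j$, and $\rho=(n-1,\dots,1,0)$. We write $V=V_\lambda$, where $\lambda=O(k)$ and $k$ is large.

Constants depend only on $n$, $p$, the global data and the bound on $\lambda/k$. We write $A\lesssim B$ for $A\le k^{O(1)}B$, and $A\sim B$ if $A\lesssim B\lesssim A$. A dimension is \emph{negligible} if it is $O(k^{d-1/10})$. We fix rational numbers $\theta,\tau,s$ and an integer $b$ with
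\[
\theta\asymp k^{-1/2},\qquad \tau\asymp k^{-1/10},\qquad s=\tau/(p+1),\qquad b\asymp k^{2/3}.
\]

All our norms have orthonormal bases, so subspaces have orthogonal complements. A norm $|\cdot|$ and a seminorm $|\cdot|'$ have a common orthogonal basis. Hence for any $c>0$ the space is the direct sum of a subspace on which $|\cdot|'\le c|\cdot|$ and a subspace on which $|\cdot|'\ge c|\cdot|$. We call this \emph{splitting at $c$}.

\section{Normed representations of large weight}\label{sec norms}
This section contains the estimates on algebraic representations that are used throughout.

Let $L\subset G$ be a standard Levi subgroup, with simple roots $\alpha_j$ for $j\in J$. A \emph{representation} of $L$ means the base change to $\Qpb$ of a representation on a finite free $\Z_p$-module, with weights $O(k)$. The lattice defines a norm $|\cdot|$. The irreducible representation $V^L_\kappa$ carries the dual Weyl lattice. For $x\in\Q^n$ put
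\[
|v|_x=|p^{-x}v|=\max_\mu|v_\mu|\,p^{\la x,\mu\ra},\qquad \|v\|^L_x=\max_{h\in L(\Z_p)}|hv|_x ,
\]
where the $v_\mu$ are the weight components of $v$. Both are log-convex in $x$, and both differ from $|v|$ by a factor $p^{O(k|x|)}$.

The norm $|\cdot|_x$ is invariant under $L_x=p^xL(\cO)p^{-x}$. For a root $\gamma$ of $L$, this group contains $\exp(ce_\gamma)$ exactly when $|c|\le p^{-\la x,\gamma\ra}$. In particular $|\cdot|_{\theta\rho}$ is invariant under the Iwahori subgroup $I_L\subset L(\Z_p)$ of matrices that are lower triangular modulo $p$. We fix representatives $\cR_L$ for $I_L\backslash L(\Z_p)$ and put $N_L=|\cR_L|$.

\subsection{Averaging}
Let $\int_L$ be the Haar functional, so that $v\mapsto\int_L lv\,dl$ is the projection onto the invariants. An irreducible representation has a contravariant form, with $(gv,w)=(v,g^Tw)$, normalized to be $1$ on a primitive highest weight vector. Tensor products get the product form, and $\Phi^t$ denotes the transpose of $\Phi$.

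\begin{lemma}\label{Haar}
\begin{enumerate}
\item The projection onto the invariants has norm $\lesssim1$ on every representation.
\item Two lattices in $V^L_\kappa$ with the same highest weight vectors define norms that are $\sim$. In particular $\sup_w|(v,w)|/|w|_x\sim|v|_{-x}$.
\item Let $W$ be a tensor product of two irreducible representations of $L$. For $\Phi\in\Hom_L(W,V)$ we have $|\Phi|\sim\sup_{\Phi'}|\tr(\Phi'^t\Phi)|/|\Phi'|$, where $\Phi'$ runs through $\Hom_L(W,V)$.
\item For $v$ in any representation, $|v|\lesssim\sup_\Phi|\Phi v|/|\Phi|$, where $\Phi$ runs through the equivariant maps to irreducible representations.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\Lambda$ be a lattice with weights $O(k)$, and let $\mathrm{St}$ be the Steinberg module of highest weight $(p^r-1)\rho$, with $p^r\asymp k$ large enough. By Kempf's theorem $\Lambda\otimes\mathrm{St}$ has a good filtration. As $\mathrm{St}$ is also a Weyl module, $H^1(L,\Lambda\otimes\mathrm{End}(\mathrm{St}))=0$; see \cite[II.4, II.B]{Jan03}. So $H^1(L,\Lambda)$ is killed by $\dim\mathrm{St}=k^{O(1)}$. Apply this to the class of the extension $0\to\Lambda^L\to\Lambda\to\Lambda/\Lambda^L\to0$.

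(2) The projection onto the highest weight line maps one lattice into the other, and its average is $\mathrm{id}/\dim V^L_\kappa$. For the second assertion, take the dual lattice.

(3) Pair $\Phi$ with a suitable map of rank one, and average that map.

(4) Choose a functional $\ell$ of norm one with $|\ell(v)|=|v|$. For an irreducible $\pi$ with orthonormal basis $u_j$, put $\Phi_{\pi,j}(v)=\int_L\ell(l^{-1}v)\,lu_j\,dl$. Then $|\Phi_{\pi,j}|\lesssim1$, and Schur orthogonality gives $\ell(v)=\sum_{\pi,j}\dim\pi\cdot u_j^*(\Phi_{\pi,j}v)$.
\end{proof}

\subsection{Crystal bases and a rank one estimate}
We use the dual canonical basis of Kashiwara and Lusztig \cite{Kas91,Lus93}, whose crystal is described in \cite{KN94}.

\begin{fact}\label{crystal}
The lattice of $V$ has a basis $\bB$ of weight vectors, indexed by the integral points of $\GT(\lambda)$, with the following property. With $\wt$ and $\varepsilon_j$ as in \eqref{GT functions}, every $v=\sum v_\bb\bb$ satisfies
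\[
\max_{r\ge m}|e_j^{(r)}v|=\max_{\varepsilon_j(\bb)\ge m}|v_\bb|\qquad(m\ge0).
\]
Here $e_j^{(r)}=e_j^r/r!$.
\end{fact}

This is dual to the statement that, in the Weyl lattice, the sum of the images of the divided powers of order at least $m$ of the $j$-th lowering operator is spanned by part of the canonical basis. Put
\[
\ex_j(\bb)=(p-1)\varepsilon_j(\bb)-\la\wt\bb,\alpha_j\ra,\qquad \bB_L(t)=\{\bb\mid\ex_j(\bb)\le t\text{ for all }j\in J\}.
\]
Thus $\bB_G(0)$ is the set of integral points of $\GT_p(\lambda)$. The function $\ex_j$ is a maximum of affine forms, each of which has a negative coefficient on $g_1^{(j)}$. Hence, for an interval $\mathcal I$ of length $t\ge1$,
\begin{equation}\label{slab}
\#\{\bb\mid \ex_j(\bb)\in\mathcal I\}=O(tk^{d-1}).
\end{equation}

For weights $\nu,\eta=O(k)$, let $H^L(\nu,\eta)$ be the span of those $\bb$ of weight $\nu$ with $\varepsilon_j(\bb)\le\la\eta,\alpha_j\ra$ for all $j\in J$. If it is nonzero, then $\eta$ and $\kappa=\eta+\nu$ are dominant for $L$. In that case put
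\[
W^L=V^L_\kappa\otimes (V^L_\eta)^*,\qquad w=v_\kappa\otimes v_{-\eta},
\]
the product of a primitive highest weight vector and a primitive lowest weight vector. Both factors carry dual Weyl lattices. By \cite[Theorem 2.1]{PRV67}, evaluation at $w$ identifies $\Hom_L(W^L,V)$ with $H^L(\nu,\eta)$. We write $y\mapsto\Phi_y$ for the inverse, and set
\[
\la y,y'\ra_L=\tr(\Phi_{y'}^t\Phi_y).
\]
Under the divided powers of the root vectors, $w$ generates the product of the two Weyl lattices. So Lemma~\ref{Haar} gives
\begin{equation}\label{PRV norms}
|y|\sim|\Phi_y|\sim\sup_{y'}|\la y,y'\ra_L|/|y'|.
\end{equation}

The number $p+1$ enters through the next lemma.

\begin{lemma}\label{rank one}
Suppose that $t=\la x,\alpha_j\ra\in[0,1]$, and let $S\cong\SL_2(\Z_p)$ be the subgroup of $K$ attached to $\alpha_j$. For $v\in V$ and $\bb\in\bB$,
\[
|v_\bb|\,p^{\la x,\wt\bb\ra}\lesssim p^{-t\ex_j(\bb)/(p+1)}\max_{h\in S}|hv|_x .
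\]
\end{lemma}
\begin{proof}
By Fact~\ref{crystal} it is enough to show, for all $\mu$ and $r$, that
\[
|e_j^{(r)}v_\mu|\,p^{\la x,\mu\ra}\lesssim p^{-t((p-1)r-\la\mu,\alpha_j\ra)/(p+1)}\max_{h\in S}|hv|_x.
\]
We may keep only the weights in $\mu+\Z\alpha_j$, and then take $x=t\alpha_j/2$. By Lemma~\ref{Haar}(4), applied to $e_j^{(r)}v_\mu$, we may assume that $v$ is a binary form of some degree $m$.

One of the $p+1$ rational residue discs of $\mathbb P^1$ contains at most $m/(p+1)$ zeros of $v$. Therefore
\[
\max_{h\in S}|hv|_x\ge p^{tm/2-tm/(p+1)}|v|.
\]
If $e_j^{(r)}v_\mu\neq0$, then $m\ge\la\mu,\alpha_j\ra+2r$. Since $|e_j^{(r)}v_\mu|\le|v|$, the inequality follows.
\end{proof}

Now let $L=L_i$ be the centralizer of $\omega_i$, where $1\le i<n$. On any representation of $G$ we define norms
\[
\mathsf n(v)=\max_{\mu,\,r\ge0}|e_i^{(r)}v_\mu|\,p^{s((p-1)r-\la\mu,\alpha_i\ra)},\qquad
|v|^{\old}=\max\Big(|v|,\max_{h\in L(\Z_p)}\mathsf n(hv)\Big).
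\]
On $V$ we have $\mathsf n(v)=\max_\bb|v_\bb|p^{s\ex_i(\bb)}$.

\begin{lemma}\label{n invariant}
Put $x_0=-s\alpha_i$. The norm $\mathsf n$ is invariant under $L_{x_0}\cap L_{px_0}$.
\end{lemma}
\begin{proof}
We have $\mathsf n(v)=\sup|\exp(ce_i)v|_{x_0}$, the supremum being over $|c|\le p^{(p+1)s}$. The group in question is generated by the diagonal matrices over $\cO$, which rescale $c$ by units, and by root elements $u=\exp(c'e_\gamma)$. Such a $u$ commutes with $e_i$ unless $\la\gamma,\alpha_i\ra=-1$. In that case $|c'|\le p^{-ps}$, and the commutator is $\exp(\pm cc'e_{\alpha_i+\gamma})$. It lies in $G_{x_0}$, because $|cc'|\le p^s=p^{-\la x_0,\alpha_i+\gamma\ra}$.
\end{proof}

\begin{lemma}\label{counting}
\begin{enumerate}
\item For any $L$ we have $\dim V\le N_L|\bB_L(b)|$.
\item Let $L=L_i$ and $m=O(1)$. Let $Y\subset V^{\oplus m}$ be a subspace on which $|\cdot|^{\old}\le p^{O(k^{4/5})}|\cdot|$. Then $\dim Y$ exceeds $mN_L|\bB_G(0)|$ by at most a negligible amount.
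\end{enumerate}
\end{lemma}
\begin{proof}
For $v\neq0$, choose $h\in\cR_L$ and $\bb$ with $|(hv)_\bb|p^{\la\theta\rho,\wt\bb\ra}=\|v\|^L_{\theta\rho}$. By Lemma~\ref{rank one}, $\ex_j(\bb)=O(\theta^{-1}\log k)$ or is negative, for each $j\in J$. So the coordinates $(hv)_\bb$ with $\bb\in\bB_L(b)$ determine $v$. This proves (1).

In (2), make the same choice in a component of $v$ where the maximum is attained. Then $|(hv)_\bb|\ge p^{-O(\theta k)}|v|$, so $s\ex_i(\bb)\le O(k^{4/5})$. Thus $\bb\in\bB_G(O(k^{9/10}))$, and \eqref{slab} concludes.
\end{proof}

\section{The Lang map and slope components}\label{sec Lang}
In this section $L$ is any standard Levi subgroup. We call $x\in\Q^n$ \emph{small} if $|x|$ is below a positive constant depending only on $n$ and $p$.

\subsection{The Lang inequality}
\begin{theorem}\label{Lang}
Let $x$ be small, and let $\varphi$ be a regular function on $L$ of degree $O(k)$ in the entries of $l$ and $l^{-1}$. Then
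\[
\Big|\int_L\varphi\Big|\lesssim\sup\{|\varphi(lh)| : l\in L_x\cap L_{px},\ h\in L(\Z_p)\}.
\]
\end{theorem}
\begin{proof}
Since $\int_L$ is invariant under inversion, we may replace $lh$ by $hl$. Scale $\varphi$ so that the supremum is $1$. We work over $\mathbb C_p$.

Let $\cU_r$ be the affinoid on which the entries of $l^{\pm1}$ have norm at most $p^r$. A function $\psi$ on $\cU_r$ is a sum of regular functions $\psi_m$ of degree at most $m$, with
\begin{equation}\label{expansion}
|\psi_m|_{L(\cO)}\le C_r\,p^{-rm}|\psi|_{\cU_r}.
\end{equation}
By Lemma~\ref{Haar}(1), $\int_L$ extends continuously to functions on $\cU_r$ for each $r>0$. The extension is invariant and kills exact forms $\psi\,dl$, where $dl$ is the invariant volume form.

Let $\phi$ raise each matrix entry to the $p$-th power, and put $\mathcal L(l)=l^{-1}\phi(l)$. Modulo $p$ this is the Lang map, which is finite \'etale of degree $|L(\mathbb F_p)|$. So $\mathcal L$ is finite \'etale on the weak completion of $L$; see \cite{MW68}. Hence for some $r>0$ it is a finite \'etale map $\cU'\to\cU_r$ of that degree, where $\cU'$ is an affinoid containing some $\cU_{r'}$ with $r'>0$. Write $\mathcal L^*dl=\mathsf J\,dl$, with $\mathsf J$ a unit on $\cU'$.

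The trace on forms commutes with the exterior derivative. So the continuous functional $\psi\mapsto\int_L\mathrm{Tr}_{\mathcal L}(\psi/\mathsf J)$ kills the image of every invariant vector field. It therefore equals $c\int_L$ for a constant $c$, first on regular functions and then, by continuity, on overconvergent ones. Taking $\psi=\mathsf J$ shows $c\ne0$. It remains to bound $\int_L\varphi_1$, where $\varphi_1=\mathrm{Tr}_{\mathcal L}(\varphi/\mathsf J)$.

We claim that $\varphi_1=O(1)$ on $L_{px}$. Let $l\in L_x\cap L_{px}$ and $h\in L(\Z_p)$. As $x$ is small, $\mathcal L(hl)\equiv\mathcal L(l)$ modulo $p^{2/3}$. By Hensel's lemma there is a point $l_h\in hl\cdot(1+p^{1/2}\mathrm{Mat}_n(\cO))$ with $\mathcal L(l_h)=\mathcal L(l)$. It lies in $h(L_x\cap L_{px})$. Letting $h$ run through representatives of $L(\mathbb F_p)$, we obtain the whole fibre. So $\varphi_1=O(1)$ on $\mathcal L(L_x\cap L_{px})$.

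Next, let $\bar l$ and $\bar l'$ be the reductions of $p^{-px}lp^{px}$ and $p^{-x}lp^x$. They run through all pairs $(mu,mu')$, where $m$ centralizes $x$ and $u,u'$ lie in the two opposite unipotent radicals defined by $x$. The element $\mathcal L(l)$ lies in $L_{px}$, with reduction
\[
\bar l^{-1}\phi(\bar l')=u^{-1}\,m^{-1}\phi(m)\,\phi(u').
\]
By Lang's theorem these fill a dense open subset of the reduction of $L_{px}$. An analytic function attains its supremum on every residue class outside a proper closed subset. This proves the claim.

Finally, $L_x\cap L_{px}$ contains the kernel of $L(\cO)\to L(\cO/p)$. So $|\varphi|\le p^{O(k)}$ on $\cU'$, and $|\varphi_1|\le p^{O(k)}$ on $\cU_r$. The function $\varphi_2(l)=\varphi_1(p^{px}lp^{-px})$ has the same integral as $\varphi_1$. It is $O(1)$ on $L(\cO)$ and at most $p^{O(k)}$ on $\cU_{r/2}$. Truncate its expansion \eqref{expansion} at a large multiple of $k$. By Lemma~\ref{Haar}(1), both the truncation and the tail have integral $\lesssim1$.
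\end{proof}

\subsection{Frobenius vectors}
Since the flag variety is projective, there are an $L$-dominant weight $\delta_0$ and an integral vector $\zeta\in V^L_{\delta_0}$ with the following property. The highest weight coefficient of $\zeta$ is $1$, and that of $h\zeta$ is divisible by $p$ for $h\in L(\Z_p)\smallsetminus I_L$.

For each weight $\nu$ of $V$ choose $\eta=\eta(\nu)\in\Z^n$ such that
\[
\delta:=\nu-(p-1)\eta=nb\,\delta_0+\delta_1,
\]
with $\delta_1$ dominant and bounded. Then $\kappa=\eta+\nu=p\eta+\delta$. Put $H^L_\nu=H^L(\nu,\eta(\nu))$. We consider only those $\nu$ with $H^L_\nu\neq0$, and write $W^L_\nu$ and $w_\nu$ for the corresponding $W^L$ and $w$. The basis of $\bigoplus_\nu H^L_\nu$ lies between $\bB_L(-O(b))$ and $\bB_L(0)$.

On $W^L_\nu$, let $|\cdot|_{x,x'}$ be the tensor product of $|\cdot|_x$ on the first factor and $|\cdot|_{x'}$ on the second.

\begin{lemma}\label{Theta}
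There are vectors $\Theta_\nu\in W^L_\nu$ with the following properties.
\begin{enumerate}
\item $|h\Theta_\nu|_{x,px}\le p^{O(b)}$ for all $h\in L(\Z_p)$ and all small $x$.
\item The vector $\Theta_\nu-w_\nu$, and the vectors $h\Theta_\nu$ for $h\in L(\Z_p)\smallsetminus I_L$, have norm at most $p^{\la\theta\rho,\nu\ra-\theta b/2}$ with respect to $|\cdot|_{\theta\rho}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the Cartan product on both tensor factors. All the norms $|\cdot|_{x,x'}$ are submultiplicative for it.

Let $\varpi$ be the highest weight of an exterior power of the standard representation of a factor of $L$, and let $(u_\mu)$ be the weight basis of that power. Put
\[
\Theta^\varpi=\sum_\mu u_\mu^p\otimes u_\mu^*\in V^L_{p\varpi}\otimes(V^L_\varpi)^*.
\]
Then $h\Theta^\varpi\equiv\Theta^\varpi$ modulo $p$ for $h\in L(\Z_p)$. Hence
\[
|h\Theta^\varpi|_{x,px}\le1\ \text{ for small }x,\qquad |h\Theta^\varpi|_{\theta\rho}\le p^{(p-1)\la\theta\rho,\varpi\ra}.
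\]
Write $\eta=\sum m_\varpi\varpi$, where $m_\varpi\ge0$ except for the determinant characters. Set
\[
\Theta'=(\zeta^{nb}v_{\delta_1}\otimes1)\prod_\varpi(\Theta^\varpi)^{m_\varpi}.
\]
Then (1) holds for $\Theta'$. Moreover $|h\Theta'|_{\theta\rho}\le p^{\la\theta\rho,\nu\ra-n\theta b}$ for $h\notin I_L$, by the choice of $\zeta$.

On a vector of weights $(\mu_1,\mu_2)$, put $d_1=\la\rho,\kappa-\mu_1\ra$ and $d_2=\la\rho,\eta+\mu_2\ra$. All components of $\Theta'$ satisfy $d_1\ge pd_2\ge0$, and the one with $d_1=0$ is $w_\nu$. Define
\[
\Theta_\nu=Q\Theta',\qquad Q=(-1)^b\binom{d_1-1}{b}.
\]
The components of $\Theta_\nu-w_\nu$ are integral and have $d_1>b$, hence $d_1-d_2>b/2$. This gives the first bound in (2).

The operator $Q$ is an integral distribution of order at most $b$ on $L$, acting on the first factor, and so is $hQh^{-1}$. The weights of such a distribution are sums of at most $b$ roots. So $hQh^{-1}$ has norm at most $p^{O(b)}$ for $|\cdot|_{x,px}$, and at most $p^{(n-1)\theta b}$ for $|\cdot|_{\theta\rho}$. The remaining bounds follow.
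\end{proof}

\begin{corollary}\label{volume}
The map
\[
\Sigma\colon\bigoplus_{h\in\cR_L}\bigoplus_\nu H^L_\nu\longrightarrow V,\qquad (y_{\nu,h})\longmapsto\sum h^{-1}\Phi_{y_{\nu,h}}(\Theta_\nu)
\]
changes norms by a factor $p^{O(b)}$ at most, and its image has negligible codimension. In particular $\dim V-N_L|\bB_L(0)|$ is negligible.
\end{corollary}
\begin{proof}
Since $\theta b\asymp k^{1/6}$, Lemma~\ref{Theta}(2) and \eqref{PRV norms} show that $h\Sigma(y)$ equals $\sum_\nu y_{\nu,h}$ up to an error whose norm at $\theta\rho$ is smaller than $\max_{\nu,h'}|y_{\nu,h'}|_{\theta\rho}$. So $\|\Sigma(y)\|^L_{\theta\rho}$ equals this maximum. This gives the first assertion, and in particular $\Sigma$ is injective. The rest follows from Lemma~\ref{counting}(1) and \eqref{slab}.
\end{proof}

\subsection{Slope components}
\begin{construction}
Define $A_\nu\colon V\to H^L_\nu$ by
\[
\la A_\nu v,y\ra_L=(v,\Phi_y\Theta_\nu)\qquad(y\in H^L_\nu).
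\]
For $h\in\cR_L$ put $A_{\nu,h}v=A_\nu(h^{-T}v)$. Together these maps form the transpose of $\Sigma$. The map $\Phi_{A_\nu v}$ is the average of $w\mapsto(\Theta_\nu,w)v$, so
\begin{equation}\label{A formula}
A_\nu v=\int_L(\Theta_\nu,l^{-1}w_\nu)\,lv\,dl.
\end{equation}
\end{construction}

\begin{proposition}\label{components}
\begin{enumerate}
\item On a subspace of $V$ of negligible codimension, $|v|\le p^{O(b)}\max_{\nu,h}|A_{\nu,h}v|$.
\item Let $x$ be small, and let $\mathsf m$ be a norm on $V$ that is invariant under $L_x\cap L_{px}$. Then $\mathsf m(A_{\nu,h}v)\le p^{O(b)}\max_{h'\in L(\Z_p)}\mathsf m(h'v)$.
\item Let $L=G$, let $x$ be small and dominant, and let $h'\in K$. Then
\[
|A_{\nu,h}v|\le p^{O(b)-\la x,\nu\ra}\|v\|^G_x\qquad\text{and}\qquad |A_{\nu,h}v|\le p^{O(b)+\la x,\nu\ra}|h'v|_{-x}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), take an orthogonal complement of the annihilator of the image of $\Sigma$.

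For (2) and (3) it suffices to treat $A_\nu$. Let $l\in L_x\cap L_{px}$ and $h\in L(\Z_p)$. The element $l$ preserves $|\cdot|_{x,px}$, and $|w_\nu|_{x,px}=p^{\la x,\delta\ra}$. So
\[
|(\Theta_\nu,(lh)^{-1}w_\nu)|\lesssim|h^{-T}\Theta_\nu|_{-x,-px}\,|w_\nu|_{x,px}\le p^{O(b)}.
\]
Also $\mathsf m(lhv)=\mathsf m(hv)$. Now (2) follows from Theorem~\ref{Lang}, applied to the coordinates of the integrand of \eqref{A formula} in a basis orthonormal for $\mathsf m$.

The first inequality in (3) is (2) for $\mathsf m=|\cdot|_x$, since $A_\nu v$ has weight $\nu$. For the second, note that $|\cdot|_{x,x}\le p^{(p-1)\la x,\eta\ra}|\cdot|_{x,px}$ on $W^G_\nu$. Therefore
\[
|(v,\Phi_y\Theta_\nu)|\lesssim|h'v|_{-x}\,|y|\,|h'^{-T}\Theta_\nu|_{x,x}\le p^{O(b)+\la x,\nu\ra}|h'v|_{-x}\,|y|,
\]
and we conclude by \eqref{PRV norms}.
\end{proof}

\section{Berezin operators and Schubert calculus}\label{sec Berezin}
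In this section we fix $1\le i<n$, put $L=L_i$ and $\omega=\omega_i$, and compare the forms $\la\,,\ra_L$ and $\la\,,\ra_G$ on $H^G(\nu,\eta)\subset H^L(\nu,\eta)$.

Let $\pi_\kappa$ be the projection of $V_\kappa$ onto its top $\omega$-weight space, which is $V^L_\kappa$. Then $\pi=\pi_\kappa\otimes\pi_\eta^*$ projects $W^G$ onto $W^L$. Precomposing $\Phi_y$ with $\int_Gg\pi g^{-1}dg$ defines the \emph{Berezin operator} $B$ on $H^G(\nu,\eta)$. It satisfies
\[
\la y,y'\ra_L=\la By,y'\ra_G,\qquad |B|\lesssim1 .
\]

\begin{theorem}\label{Berezin}
For each weight $\nu$ of $V$ let $\eta_\nu=O(k)$ be a weight, and assume that the numbers $\la(p-1)\eta_\nu-\nu,\alpha_i\ra$ all lie in one interval of length $O(b)$. Fix $c>0$. Then every subspace of $\bigoplus_\nu H^G(\nu,\eta_\nu)$ on which $|By|\le p^{-ck^{3/4}}|y|$ has negligible dimension.
\end{theorem}

Until the final step we fix $\nu$ and $\eta$ with $H=H^G(\nu,\eta)\ne0$. After twisting by determinants, $\eta$, $\lambda$ and $\kappa=\eta+\nu$ are partitions, of sizes $|\eta|+|\lambda|=|\kappa|=O(k)$.

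\subsection{The eigenvalues}
For a partition $\gamma$ with at most $n$ parts, put $\gamma^+=\gamma+\rho$ and $\mathsf v_\gamma=\prod_{j<j'}(\gamma^+_j-\gamma^+_{j'})$. Let $R$ be the space of polynomials in $z$ of degree at most $\kappa_1^+$, with the Gauss norm. For an $n$-dimensional subspace $E\subset R$, let $P_\gamma(E)$ be its Pl\"ucker coordinate for the monomials $z^{\gamma_j^+}$. Its Wronskian is $\Wr(E)=\sum_\gamma\mathsf v_\gamma P_\gamma(E)z^{|\gamma|}$. We scale the coordinates so that the Wronskian is monic.

Let $Z$ be the set of those $E$ whose orders of vanishing are $\eta^+$ at $0$ and $\lambda^+$ at $-1$, and whose degrees are $\kappa^+$. For $E\in Z$ we have $\Wr(E)=z^{|\eta|}(z+1)^{|\lambda|}$. We use two known theorems.

\begin{fact}[Mukhin--Tarasov--Varchenko \cite{MTV09}]\label{MTV}
The three Schubert varieties defining $Z$ meet transversally. In particular $|Z|=\dim H$.
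\end{fact}

\begin{fact}[Karp--Purbhoo {\cite[Theorem 1.3]{KP23}}]\label{KP}
Let $z_1,\dots,z_{|\kappa|}$ be complex numbers. For a set $X$ of $|\gamma|$ indices, let $\mathsf e_\gamma(X)$ be the central idempotent of type $\gamma$ for the symmetric group of $X$. The elements
\[
\beta_\gamma(t)=\sum_{X}\mathsf e_\gamma(X)\prod_{j\notin X}(z_j+t)
\]
commute. Their systems of eigenvalues on the Specht module of $\kappa$ correspond to the spaces $E$ with degrees $\kappa^+$ and Wronskian $\prod(z+z_j)$. The eigenvalue of $\beta_\gamma(t)$ is $\mathsf v_\gamma P_\gamma$ of the translate $\{f(z+t)\mid f\in E\}$.
\end{fact}

\begin{proposition}\label{eigenvalues}
Put $\gamma=(\kappa_1,\dots,\kappa_i,\eta_{i+1},\dots,\eta_n)$. The eigenvalues of $B$ on $H$ are
\[
\frac{\dim V^L_\gamma}{\dim V_\gamma}\,\mathsf v_\gamma P_\gamma(E)\qquad(E\in Z).
\]
\end{proposition}
\begin{proof}
Take $z_j=0$ for the first $|\eta|$ indices and $z_j=1$ for the others. The $\beta_{\gamma'}(t)$ commute with $S_{|\eta|}\times S_{|\lambda|}$. So they act on $H=\Hom_G(V_\kappa,V_\eta\otimes V)$, which by Schur--Weyl duality is the multiplicity space of type $(\eta,\lambda)$ in the Specht module.

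If $|\gamma'|=|\eta|$, then $\beta_{\gamma'}(0)$ is a central idempotent of $S_{|\eta|}$. If $|\gamma'|=|\lambda|$, then $\pm\beta_{\gamma'}(-1)$ is one of $S_{|\lambda|}$. So an eigenvector belonging to $E\in Z$ has type $(\eta,\lambda)$. By Fact~\ref{MTV}, each $E\in Z$ occurs exactly once in $H$, and nothing else occurs.

It remains to compare $B$ with $\beta_\gamma(0)$. We may work over $\R$, where contravariant forms are positive definite. Let $S=S_1\oplus S_2$ be the standard representation, where $\omega$ has weight $1$ on $S_1$ and $0$ on $S_2$. Embed $V$ in $S^{\otimes|\lambda|}$. For $\Phi\colon V_\kappa\to V_\eta\otimes S^{\otimes|\lambda|}$, our two forms are the squared Hilbert--Schmidt norms of $\Phi$ and of $(\pi_\eta\otimes1)\Phi\pi_\kappa$.

In the image of the second map, exactly $m_1=\la\omega,\nu\ra$ tensor factors lie in $S_1$. So its squared norm is a sum over the subsets $X_0$ of $m_1$ factors. For a given $X_0$, regard $\Phi$ as an equivariant map
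\[
V_\kappa\otimes(S^*)^{\otimes(|\lambda|-m_1)}\longrightarrow V_\eta\otimes S^{\otimes X_0}.
\]
Both sides have top $\omega$-weight $\la\omega,\kappa\ra$, and the term of $X_0$ is the squared norm of this map on that weight space. A common constituent $V_{\gamma'}$ of the two sides has $\eta\subset\gamma'\subset\kappa$ and $|\gamma'|=|\gamma|$. It reaches that weight only if $\gamma'=\gamma$.

So the term of $X_0$ is $\dim V^L_\gamma/\dim V_\gamma$ times the squared norm of $\mathsf e_\gamma(X)\Phi$, where $X$ consists of $X_0$ and the first $|\eta|$ indices. Summing over $X_0$ gives $B=(\dim V^L_\gamma/\dim V_\gamma)\beta_\gamma(0)$.
\end{proof}

\subsection{The flags of a solution}
The next estimate, and its proof, are due to Dwork and Robba \cite{DR80}.

\begin{lemma}\label{DR}
For $f_1,\dots,f_m\in R$ with $m=O(1)$, we have $|\Wr(f_1,\dots,f_m)|\sim|f_1\wedge\dots\wedge f_m|$.
\end{lemma}
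\begin{proof}
The inequality $\le$ is clear. Let $\mathcal K=\Qpb(z)$, with the Gauss norm. We claim that for linearly independent $f_j\in\mathcal K$, the $\mathcal K$-span of the series $f_j(z+T)$ has a basis $u_j=T^j/j!+\cdots$, for $0\le j<m$, in which the coefficient of $T^l$ in $u_j$ has norm at most $\max(1,l)^j$. Indeed, take $u_0=f_1(z+T)/f_1(z)$. Apply induction to the derivatives $(f_j/f_1)'$ for $j\geq2$, integrate the resulting basis in $T$, and multiply by $u_0$.

The matrix expressing the $f_j(z+T)$ in this basis has determinant $\Wr(f_1,\dots,f_m)$. So each $m\times m$ minor of Taylor coefficients of order $O(k)$ has norm $\lesssim|\Wr|$. For polynomials, the values of these minors at $z=0$ are the coordinates of the wedge product.
\end{proof}

Let $E\in Z$. At each $a\in\{0,-1,\infty\}$, the order of vanishing defines a full flag $\mathcal F^a$ in $E$; here $\ord_\infty=-\deg$. After choosing an orthonormal basis of $E$, these flags give an $\cO$-point $\mathcal F(E)$ of $\mathrm{Fl}_n^3$. Let $\Delta$ be the determinant of $\mathcal F^0_i\oplus\mathcal F^\infty_{n-i}\to\cO^n$, the lower indices being dimensions. It is an $\SL_n$-invariant section of a line bundle on $\mathrm{Fl}_n^3$, nonzero modulo $p$.

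\begin{lemma}\label{Delta}
With $\gamma$ as in Proposition~\ref{eigenvalues}, $|P_\gamma(E)|\sim|\Delta(\mathcal F(E))|$.
\end{lemma}
\begin{proof}
By Lemma~\ref{DR}, the largest Pl\"ucker coordinate has norm $\sim1$. So do $P_\eta=1/\mathsf v_\eta$ and $P_\kappa=1/\mathsf v_\kappa$. Hence the wedge product of the functionals on $E$ given by the coefficients of $z^{\eta_j^+}$, for $j>i$, has norm $\sim1$. The same holds for the coefficients of $z^{\kappa_j^+}$ with $j\le i$. These two families cut out $\mathcal F^0_i$ and $\mathcal F^\infty_{n-i}$, and $P_\gamma$ is the wedge product of all of them.
\end{proof}

We now recall the sections used in \cite{Bel04}. Fix $E\in Z$. Let $\mathcal H^a_j\subset R/E$ be the image of the polynomials whose order at $a$ is at least that of a general element of $\mathcal F^a_j(E)$. For any triple of flags $\mathcal F$ on an $n$-dimensional space $S$, let $\mathcal T_a$ be the space of maps $\psi\colon S\to R/E$ with $\psi(\mathcal F^a_j)\subset\mathcal H^a_j$ for all $j$. The map
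\begin{equation}\label{Jacobian}
\Hom(S,R/E)\longrightarrow\bigoplus_a\Hom(S,R/E)/\mathcal T_a
\end{equation}
goes between spaces of equal dimension. Use the lattices induced by the Gauss norm. Then its determinant is an integral invariant section
\[
\vartheta_E\in\mathcal V:=(V_\eta^*\otimes V_\lambda^*\otimes V_\kappa)^{\SL_n}
\]
of a line bundle on $\mathrm{Fl}_n^3$ that does not depend on $E$.

If $E'\in Z$ and $E'\ne E$, then the projection $E'\to R/E$ lies in the kernel of \eqref{Jacobian}. So
\begin{equation}\label{diagonal}
\vartheta_E(\mathcal F(E'))=0\qquad(E'\neq E).
\end{equation}
For $S=E$, the $\mathcal T_a$ are the tangent spaces of the Schubert varieties, and $\vartheta_E(\mathcal F(E))\ne0$ by Fact~\ref{MTV}. We need a quantitative form of this. The direct height estimate would lose a factor $k$.

\begin{proposition}\label{Jacobian bound}
$\sum_{E\in Z}v_p\big(\vartheta_E(\mathcal F(E))\big)=O(|Z|\,k\log k)$.
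\end{proposition}
\begin{proof}
For $\psi\colon E\to R/E$, let $\mathsf d(\psi)$ be the norm of its image under \eqref{Jacobian}. Let $D$ be the monic differential operator of order $n$ with kernel $E$, namely
\[
Dg=\Wr(f_1,\dots,f_n,g)/\Wr(f_1,\dots,f_n)
\]
for a basis $(f_j)$ of $E$. Let $D_\psi=\sum_{r<n}a_r\partial^r$ be the operator with $D_\psi f=D\psi(f)$ for $f\in E$. Its coefficients have poles only at $0$, $-1$ and $\infty$. Put $|D_\psi|=\max|a_r|$. By Cramer's rule and Lemma~\ref{DR}, applied to $n$ and to $n+1$ polynomials, we have $|D_\psi|\sim|\psi|$.

Call such an operator \emph{Fuchsian at $a$} if each $a_r$ has a pole of order at most $n-r$ at $a$, or degree at most $r-n$ when $a=\infty$. The operators that are Fuchsian at all three points form a fixed space $\mathcal S$ of dimension $O(1)$, defined over $\Q$. If $\psi\in\mathcal T_a$, then $D_\psi$ is Fuchsian at $a$. This follows from Cramer's rule in a basis of $E$ with distinct orders at $a$.

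The three points are distinct modulo $p$. So the Gauss norm of $a_r$ is the largest coefficient in its partial fraction expansion, and it bounds all the Laurent coefficients at the three points. It follows that there is $D'\in\mathcal S$ with
\begin{equation}\label{near Fuchsian}
|D_\psi-D'|\lesssim\mathsf d(\psi).
\end{equation}
Consequently $|\psi|\lesssim\mathsf d(\psi)$ whenever $D_\psi$ lies in an orthogonal complement of $\mathcal S$. Thus all but $O(1)$ of the $O(k)$ elementary divisors of \eqref{Jacobian} have valuation $O(\log k)$.

To bound the remaining ones, put $f_l^\vee=\pm\Wr(f_1,\dots,\widehat{f_l},\dots,f_n)/\Wr(f_1,\dots,f_n)$. With the usual signs, the solutions of $Dg=h$ are $g=\sum_lf_l\int f_l^\vee h$. For an operator $D'$, let $\mathrm{Res}(D')$ list the residues of the functions $f_l^\vee D'f_j$ at $0$ and $-1$. Then $\mathrm{Res}(D_\psi)=0$.

On the other hand, $\mathrm{Res}$ is injective on $\mathcal S$. Suppose that $D'\in\mathcal S$ and $\mathrm{Res}(D')=0$. For each $f\in E$, the equation $Dg=D'f$ then has a rational solution, with poles only at the three points. In a basis with distinct orders $o_l$ at a finite point $a$, we have $\ord_af_l^\vee=n-1-o_l$. The formula for $g$ shows that, modulo $E$, the order of $g$ at $a$ is at least that of $f$. The same argument works at $\infty$. So $f\mapsto g$ lies in $\bigcap_a\mathcal T_a=0$, and $D'=0$.

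By Fact~\ref{KP}, each $|\kappa|!\,\mathsf v_{\gamma'}P_{\gamma'}(E)$ is an algebraic integer whose conjugates are at most $k^{O(k)}$ in complex absolute value. So a fixed integer multiple of the echelon basis of $E$ has algebraic integer coefficients of size $k^{O(k)}$. Use this basis, and multiply the $f_l^\vee$ by the leading coefficient of its Wronskian. Then $\mathrm{Res}$ has $p$-adic norm at most $1$, and its matrix on $\mathcal S$ has $O(1)$ entries, which are algebraic integers of size $k^{O(k)}$.

Choose a nonzero maximal minor $m_E$ of this matrix, compatibly with the action of $\mathrm{Gal}(\overline\Q/\Q)$ on $Z$. Then $\prod_Em_E$ is a nonzero integer, so
\[
\sum_Ev_p(m_E)=O(|Z|\,k\log k).
\]
In \eqref{near Fuchsian} we have $|\mathrm{Res}(D')|\lesssim\mathsf d(\psi)$, and therefore $|\psi|\lesssim|m_E|^{-1}\mathsf d(\psi)$. So each of the remaining elementary divisors has valuation at most $v_p(m_E)+O(\log k)$.
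\end{proof}

\begin{proof}[Proof of Theorem~\ref{Berezin}]
Call $E\in Z$ \emph{bad} if $v_p(\Delta(\mathcal F(E)))\ge k^{1/2}$, and let $m_\nu$ be the number of bad $E$. Put $t'=\lceil k^{3/4}\rceil$. Multiplication by $\Delta^{t'}$ is an isometry. So $\mathcal V$ has an orthonormal basis in which all but at most
\[
c_\nu=\dim H^G(\nu,\eta_\nu)-\dim H^G(\nu,\eta_\nu-t'\omega)
\]
elements are integral multiples of $\Delta^{t'}$.

Apply the Cauchy--Binet formula to the matrix $(\vartheta_E(\mathcal F(E')))$, with $E$ and $E'$ bad. Its determinant has valuation at least $k^{1/2}t'(m_\nu-c_\nu)$. By \eqref{diagonal} the matrix is diagonal. So Proposition~\ref{Jacobian bound} gives
\[
m_\nu\le c_\nu+O(|Z|\,k^{-1/4}\log k).
\]
By \eqref{slab} and the hypothesis, $\sum_\nu c_\nu=O(k^{d-1/4})$. Hence $\sum_\nu m_\nu$ is negligible.

By Proposition~\ref{eigenvalues} and Lemma~\ref{Delta}, all but negligibly many eigenvalues of $B$ on the direct sum have valuation $O(k^{1/2})$. The Hodge polygon of $B$ lies below its Newton polygon. So, after discarding the same number of largest elementary divisors, the valuations of the others have sum $O(k^{d+1/2})$. Each of them is at least $-O(\log k)$. Therefore only $O(k^{d-1/4})$ of them can reach $ck^{3/4}$.
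\end{proof}

\section{Hecke operators on normed spaces of forms}\label{sec Hecke}
We return to $M=M_\lambda$. Give $\sigma^\vee$ an invariant norm, and put
\[
|f|=\sup_g|f(g)|,\qquad \|f\|_x=\sup_g|f(g)|_x .
\]
Evaluation at representatives of the double cosets identifies $M$ isometrically with $V^{\oplus m_0}$, where $m_0$ does not depend on $\lambda$. The largest norm of a term in the sum defining $T_if$ is $\|f\|_{\omega_i}$.

\subsection{Absence of cancellation}
\begin{theorem}\label{no cancellation}
For $1\le i<n$, there is a subspace of $M$ of negligible codimension on which $|T_if|\ge p^{-O(k^{9/10})}\|f\|_{\omega_i}$.
\end{theorem}
\begin{proof}
Write $T=T_i$, $\omega=\omega_i$ and $L=L_i$.

\emph{Step 1: the two ends of an edge.}
Let $P=K\cap G_\omega$. It has index $N_G/N_L$ in $K$ and preserves $|\cdot|_{t\omega}$ for $0\le t\le1$. Let $(g_a)$ represent the double cosets of level $U^{\mathfrak p}P$. Let $\mathbf V=\bigoplus_aV\otimes\sigma^\vee=V^{\oplus m}$, where $m=m_0N_G/N_L$.

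The dual $M'$ of $M$ is the space of forms with values in $V^*\otimes\sigma$. We identify $V^*$ with $V$ by the contravariant form, and $\sigma$ with $\sigma^\vee$ as normed spaces by dual orthonormal bases. For $f\in M$ and $f'\in M'$ define elements of $\mathbf V$ by
\[
y(f)=\big(p^{-(1-\tau)\omega}f(g_a)\big)_a,\qquad y'(f')=\big(p^{-\tau\omega}f'(g_ap^\omega)\big)_a .
\]
Then
\[
|y(f)|=\|f\|_{(1-\tau)\omega},\qquad|y'(f')|=\|f'\|_{\tau\omega},\qquad \la Tf,f'\ra=(y(f),y'(f')).
\]
The sets of values of $f$ and of $f'$ are stable under $K$. So Lemma~\ref{rank one}, at $x=(1-\tau)\omega$ and at $x=\tau\omega$, gives
\begin{equation}\label{both old}
|y(f)|^{\old}\lesssim|y(f)|,\qquad |y'(f')|^{\old}\lesssim|y'(f')|.
\end{equation}
Put $X'=y'(M')$. By Corollary~\ref{volume}, $\dim X'=m_0\dim V$ differs negligibly from $mN_L|\bB_G(0)|$.

Split $M$ at $p^{-C\tau k}$, for the seminorm $|Tf|$ and the norm $\|f\|_\omega$, with $C$ a large constant. Let $Y\subset\mathbf V$ be the image under $y$ of the summand on which $T$ is small. For $C$ large enough,
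\begin{equation}\label{almost orthogonal}
|(y,y')|\le p^{-\tau k}|y||y'|\qquad(y\in Y,\ y'\in X').
\end{equation}
We must show that $\dim Y$ is negligible.

\emph{Step 2: the far end contains almost all old vectors.}
Let $|y|^\vee=\sup_{u\in\mathbf V}|(y,u)|/|u|^{\old}$ and $N=k^{4/5}$. Split $Y=Y_1\oplus Y_2$ so that $|\cdot|^\vee\le p^{-N}|\cdot|$ on $Y_1$ and $|\cdot|^\vee\ge p^{-N}|\cdot|$ on $Y_2$.

By duality there is a subspace $Y_2'\subset\mathbf V$, of the same dimension as $Y_2$, such that for each $u\in Y_2'$ some nonzero $y\in Y_2$ has
\[
|(y,u)|=|y|^\vee|u|^{\old}\ge p^{-N}|y||u|^{\old}.
\]
In particular $|u|^{\old}\lesssim p^N|u|$. Let $y'\in X'$. If $|y'|>|u|$, then $|u+y'|=|y'|$. If $|y'|\le|u|$, then pairing with $y$ and using \eqref{almost orthogonal} gives $|u|^{\old}\lesssim p^N|u+y'|$. In both cases
\[
\max(|u|^{\old},|y'|^{\old})\lesssim p^N|u+y'|.
\]
So the sum $X'+Y_2'$ is direct, and Lemma~\ref{counting}(2) applies to it. Hence $\dim Y_2$ is negligible.

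\emph{Step 3: reduction to the Berezin operator.}
Apply the maps $A_{\nu,h}$ for the group $L$ to each of the $m$ components of $y\in Y_1$. By Proposition~\ref{components}(1), after passing to a subspace of negligible codimension we have $|y|\le p^{O(b)}\max|A_{\nu,h}y|$.

Let $t=\lceil k^{17/20}\rceil$, so that $st\asymp k^{3/4}$, and put $\eta_\nu=\eta(\nu)+t\omega$. Using the basis $\bB$, write
\[
A_{\nu,h}y=y^0_{\nu,h}+y^1_{\nu,h},
\]
where the components of $y^0_{\nu,h}$ lie in $H^G(\nu,\eta_\nu)$, and $y^1_{\nu,h}$ involves only those $\bb$ with $\varepsilon_i(\bb)>\la\eta_\nu,\alpha_i\ra$. Such $\bb$ have $\ex_i(\bb)\ge t-O(b)$. By Lemma~\ref{n invariant}, Proposition~\ref{components}(2) and \eqref{both old}, we have $\mathsf n(A_{\nu,h}y)\le p^{O(b)}|y|$. Therefore
\begin{equation}\label{truncation}
|y^1_{\nu,h}|\le p^{O(b)-st}|y|,\qquad |y|\le p^{O(b)}\max_{\nu,h}|y^0_{\nu,h}|.
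\end{equation}

Let $u\in H^G(\nu,\eta_\nu)$, with its $G$-map $\Phi_u\colon W^G\to V$. Adding $t\omega$ to both $\kappa$ and $\eta$ does not change $W^L_\nu$ as a representation of $L$. So we may regard $\Theta_\nu$ as an element of $W^L\subset W^G$.

Consider a vector of $W^L$ with weights $(\kappa',-\eta')$. Its first factor is killed by $e_i$, and its second factor by the opposite root vector. So it is killed by $e_i^{(r)}$ for $r>\la\eta',\alpha_i\ra$. It follows that $\mathsf n\le|\cdot|_{x_0,px_0}$ on $W^L$, where $x_0=-s\alpha_i$. The shift by $t\omega$ multiplies this last norm by $p^{(p-1)st}$. So Lemma~\ref{Theta}(1) gives
\[
|h^{-1}\Phi_u\Theta_\nu|^{\old}\le p^{O(k^{3/4})}|u|.
\]
Since $y\in Y_1$, we obtain, for each component,
\[
|\la A_{\nu,h}y,u\ra_L|=|(y,h^{-1}\Phi_u\Theta_\nu)|\le p^{O(k^{3/4})-N}|y||u|.
\]
Together with \eqref{truncation} and \eqref{PRV norms}, this gives
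\[
\max_{\nu,h}|By^0_{\nu,h}|\le p^{-st/2}\max_{\nu,h}|y^0_{\nu,h}|.
\]
The linear map $y\mapsto(y^0_{\nu,h})$ is injective, with values in $O(1)$ copies of $\bigoplus_\nu H^G(\nu,\eta_\nu)$. By Theorem~\ref{Berezin}, $\dim Y_1$ is negligible.
\end{proof}

\subsection{Congruences between eigenforms}
Here we use the remaining hypotheses of Situation~\ref{situation}, through the following known results.

\begin{fact}\label{automorphic}
We have $M=\bigoplus_\Pi M_\Pi$, where $\Pi$ runs through conjugate self-dual cuspidal representations of $\GL_n(\mathbb A_F)$. The spherical Hecke operators at split places act on $M_\Pi$ by the eigenvalues of $\Pi$. Moreover:
\begin{enumerate}
\item $\dim M_\Pi=O(1)$;
\item $\Pi$ is tempered at all finite places, and has analytic conductor $k^{O(1)}$;
\item $L(z,\Pi\times\widetilde\Pi')$ is entire for $\Pi\neq\Pi'$. For $\Pi=\Pi'$ it has a simple pole at $z=1$, with residue at least $k^{-O(1)}$. Away from that pole it is bounded by $(k(1+|z|))^{O(1)}$ for $\frac34\le\mathrm{Re}\,z\le2$.
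\end{enumerate}
\end{fact}

Base change and multiplicity one are \cite[Corollaire 5.3, Th\'eor\`emes 5.4 and 5.9]{Lab11}; the base change is cuspidal because of the place $v_0$. Part (1) then follows from uniform admissibility \cite{Ber74}. Temperedness is \cite[Corollary VII.1.11]{HT01}. Part (3) is in \cite[\S1 and Theorem 3]{Bru06}.

\begin{proposition}\label{congruences}
There is a norm $|\cdot|^*$ on $M$ for which the $M_\Pi$ are orthogonal, and a subspace $M^*\subset M$ of codimension $O(k^d/\log k)$ on which
\[
\big|\log_p(|f|^*/|f|)\big|\le k\log^2k.
\]
\end{proposition}
\begin{proof}
Let $m\le k^{O(1)}$ be the number of $\Pi$. Let $\mathcal P$ be the set of primes $w$ of $F$ that are split over $F^+$ and prime to $p$, to $v_0$ and to the level. Consider monomials in the Hecke operators $T_{w,j}$ with $w\in\mathcal P$ and $1\le j\le n$. Define the \emph{norm} of a monomial multiplicatively, giving $T_{w,j}$ the norm $\mathrm Nw^j$.

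We first show that the $m$ systems of eigenvalues are linearly independent on the monomials of norm $k^{O(1)}$. This is the usual almost orthogonality argument, as in \cite{DK00}. For a finitely supported family of partitions $\underline\gamma=(\gamma_w)_{w\in\mathcal P}$, let $\mathsf s_{\underline\gamma}(\Pi)$ be the product of the Schur polynomials of the Satake parameters. It is the eigenvalue of a linear combination of monomials of norm $\mathrm N\underline\gamma=\prod\mathrm Nw^{|\gamma_w|}$. By Cauchy's identity,
\[
\sum_{\underline\gamma}\mathsf s_{\underline\gamma}(\Pi)\overline{\mathsf s_{\underline\gamma}(\Pi')}\,\mathrm N\underline\gamma^{-z}
\]
is the part of $L(z,\Pi\times\widetilde\Pi')$ at $\mathcal P$. By temperedness, the omitted Euler product is bounded above and below on $\mathrm{Re}\,z\ge\frac34$.

Replace $\mathrm N\underline\gamma^{-z}$ by a nonnegative smooth cutoff at $\mathrm N\underline\gamma\asymp X$, and shift the contour to $\mathrm{Re}\,z=\frac34$. The resulting Gram matrix is a diagonal matrix with entries at least $k^{-O(1)}X$, plus a matrix with entries $O(k^{O(1)}X^{3/4})$. It is invertible when $X$ is a large power of $k$. This proves the independence.

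Next we estimate sizes. Realize $V$ in the polynomials on $n\times n$ matrices, twisted by a power of the determinant. It is spanned by products of $O(k)$ minors. As coordinates of $f\in M$, take the coefficients of $g_{\mathfrak p}f(g)$ at the fixed representatives $g$. These coordinates define a rational structure on $M$ over a fixed number field $F'$. They also define an $\cO$-lattice $\Lambda$, whose norm differs from $|\cdot|$ by $p^{O(k)}$.

In these coordinates, $T_{w,j}$ is a sum of $\mathrm Nw^{O(1)}$ terms, each given by an element of $\cG(F^+)$ and a value of $\sigma^\vee$. The entries of such an element and of its inverse are bounded at infinity, and have denominators dividing a fixed multiple of $\mathrm Nw$. So each monomial of norm $k^{O(1)}$ has a nonzero integer multiple that preserves integrality of coordinates and increases their complex absolute values by at most $k^{O(k)}$.

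Choose $m$ such multiples $S_1,\dots,S_m$ whose matrix of eigenvalues $\mathsf A$ is invertible. Then $(\det\mathsf A)^2$ is a nonzero integer of $F'$, with conjugates at most $k^{O(km)}$. So $v_p(\det\mathsf A)=O(k^{d+1}\log k)$.

Let $e_\Pi$ be the projection onto $M_\Pi$, and let $r=\max\dim M_\Pi=O(1)$. Choose $f_1,\dots,f_r\in M$, with coordinates in $\cO_{F'}$ of size $k^{O(k)}$, such that the $e_\Pi f_l$ span $M_\Pi$ for every $\Pi$. This is possible, because it is enough to avoid the zeros of a nonzero polynomial of degree $\dim M$. Put
\[
\Lambda_0=\sum_{j,l}\cO\,S_jf_l,\qquad\Lambda^*=\sum_{\Pi,l}\cO\,e_\Pi f_l .
\]
Then $\Lambda_0\subset\Lambda\cap\Lambda^*$. Measure indices by the valuation of the determinant. The index of $\Lambda_0$ in $\Lambda^*$ is at most $r\,v_p(\det\mathsf A)$. Its index in $\Lambda$ is at most the valuation of a nonzero minor of order $\dim M$ of the coordinates of the $S_jf_l$, which is again $O(k^{d+1}\log k)$.

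So the valuations of the elementary divisors of $\Lambda^*$ relative to $\Lambda$ have absolute values with sum $O(k^{d+1}\log k)$. Let $|\cdot|^*$ be the norm of $\Lambda^*$. In a common orthogonal basis, discard the vectors for which that absolute value exceeds $\frac12k\log^2k$. The rest span $M^*$.
\end{proof}

\section{Distribution of slopes}\label{sec distribution}
In this section we prove Theorem~\ref{main}. Since $\xi$ is regular, $\dim M\asymp k^d$, so negligible dimensions are $o(\dim M)$.

We use the maps $A_{\nu,h}$ for $L=G$, applied to each component of $M=V^{\oplus m_0}$, and put $a_\nu(f)=\max_h|A_{\nu,h}f|$. By Proposition~\ref{components}(1) and Theorem~\ref{no cancellation}, there is a subspace $M^\circ\subset M$ of negligible codimension on which
\begin{equation}\label{good}
|f|\le p^{O(b)}\max_\nu a_\nu(f),\qquad\|f\|_{\omega_i}\le p^{O(k^{9/10})}|T_if|\quad(1\le i<n).
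\end{equation}
For $0\ne f\in M^\circ$ put $r_i(f)=\log_p(|T_if|/|f|)$.

\begin{lemma}\label{rates}
There is a constant $c>0$ such that, for $0\neq f\in M^\circ$ and all $\nu$,
\begin{align*}
a_\nu(f)&\le p^{O(k^{9/10})-c(\la\omega_i,\nu\ra-r_i(f))}\,|f|,\\
a_\nu(T_if)&\le p^{O(k^{9/10})-c(r_i(f)-\la\omega_i,\nu\ra)}\,|T_if|.
\end{align*}
If also $T_if\in M^\circ$, then $r_i(T_if)\ge r_i(f)-O(k^{9/10})$.
\end{lemma}
\begin{proof}
Fix a rational $c\in(0,1)$ such that $c\omega_i$ is small. By log-convexity and \eqref{good},
\[
\|f\|_{t\omega_i}\le p^{O(k^{9/10})+tr_i(f)}|f|\qquad(0\le t\le1).
\]
The first inequality follows from the case $t=c$ and the first bound in Proposition~\ref{components}(3).

A term $v=hp^{-\omega_i}f(ghp^{-\omega_i})$ of $T_if(g)$ satisfies $|h^{-1}v|_{-c\omega_i}\le\|f\|_{(1-c)\omega_i}$. So the second inequality follows from the case $t=1-c$ and the second bound in Proposition~\ref{components}(3).

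For the last assertion, choose $\nu$ with $a_\nu(T_if)\ge p^{-O(b)}|T_if|$. The second inequality for $f$ and the first for $T_if$ give
\[
r_i(f)-O(k^{9/10})\le\la\omega_i,\nu\ra\le r_i(T_if)+O(k^{9/10}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For an eigenform with eigenvalues $t_i$, put $u_i=k^{-1}\log_p|t_i|\in[-\infty,O(1)]$. Since $|T_nf|=p^{\la\omega_n,\lambda\ra}|f|$, the number $u_n$ tends to $\la\omega_n,\xi\ra$. Let $\mu'$ be the image of $\mu_\xi$ under $\nu\mapsto(\la\omega_i,\nu\ra)_{i<n}$. We show that $(u_i)_{i<n}$ becomes equidistributed with respect to $\mu'$. Put $m=\lceil\log^3k\rceil$.

First, no mass escapes to $-\infty$. By \eqref{good}, $|T_if|\ge p^{-C_0k}|f|$ on $M^\circ$, for a constant $C_0$. Let $S$ be the sum of the eigenspaces with $u_i\le-C_0-1$. Suppose that $f\in S$, that $T_i^jf\in M^\circ$ for $0\le j<m$, and that $f$ and $T_i^mf$ lie in $M^*$. Then
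\[
p^{-mC_0k}|f|\le|T_i^mf|\le p^{-m(C_0+1)k+2k\log^2k}|f|,
\]
so $f=0$. These conditions have total codimension $o(k^d)$. Hence $\dim S=o(k^d)$.

Now fix a compact box $\Omega=\prod_{i<n}[c_i,c_i']$, and let $S$ be the sum of the eigenspaces with $(u_i)\in\Omega$. The $T_i$ are invertible on $S$. Let $S'\subset S$ consist of those $f$ such that, for every $i<n$,
\[
T_i^jf\in M^\circ\ \text{ for }|j|\le m,\qquad f,\ T_i^{m}f,\ T_i^{-m}f\in M^*.
\]
It has codimension $o(k^d)$ in $S$. For $0\neq f\in S'$, Proposition~\ref{congruences} gives
\[
\sum_{j=0}^{m-1}r_i(T_i^jf)\le mc_i'k+2k\log^2k,\qquad
\sum_{j=-m}^{-1}r_i(T_i^jf)\ge mc_ik-2k\log^2k .
\]
By Lemma~\ref{rates}, the sequence $j\mapsto r_i(T_i^jf)$ is increasing up to a total error $O(mk^{9/10})$. Therefore
\[
r_i(f)\le c_i'k+o(k),\qquad r_i(T_i^{-1}f)\ge c_ik-o(k).
\]

Let $\Omega'$ be a box containing $\Omega$ in its interior. Apply the first inequality of Lemma~\ref{rates} to $f$, and the second to $T_i^{-1}f$. We find a constant $c'>0$ such that $a_\nu(f)\le p^{-c'k}|f|$ unless $(\la\omega_i,\nu\ra)_i\in k\Omega'$. By \eqref{good}, the maps $A_{\nu,h}$ for the remaining $\nu$ are jointly injective on $S'$. So
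\[
\dim S\le m_0N_G\cdot\#\{\bb\in\bB_G(0)\mid(\la\omega_i,\wt\bb\ra)_i\in k\Omega'\}+o(k^d).
\]
By Corollary~\ref{volume}, $\dim M=m_0N_G|\bB_G(0)|+o(k^d)$. Counting lattice points in $\GT_p(\lambda)$ and then shrinking $\Omega'$, we obtain
\[
\limsup_{k\to\infty}\frac{\dim S}{\dim M}\le\mu'(\Omega).
\]
Every limit of the empirical measures is thus a probability measure bounded above by $\mu'$, and so equals $\mu'$.

Finally, $\mu_\xi$ is carried by the strictly decreasing vectors. Indeed, $\varepsilon_i\ge0$ forces $\wt_i\ge\wt_{i+1}$ on $\GT_p(\xi)$, and equality holds only on a set of volume zero. So, for a proportion of eigenforms tending to $1$, each point $(i,v_p(p^{i(i-1)/2}t_i))$ is a vertex of the Newton polygon. For those eigenforms $\la\omega_i,\slp(f)\ra=ku_i+O(1)$ for all $i$. The theorem follows.
\end{proof}

\end{document}
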